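\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{propx}[thmx]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\wM}{\widetilde M}
\newcommand{\hM}{\widehat M}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Developing maps in signature $(2,2)$]{Surjectivity of the developing map of closed flat pseudo-Riemannian manifolds of signature $(2,2)$}
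\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the developing map of every closed flat pseudo-Riemannian manifold of signature $(2,2)$ is onto $\R^{2,2}$, and that the manifold is complete as soon as one point has finitely many preimages. Diaf, Galiay and Hanounah had obtained surjectivity for Kleinian manifolds. Here nothing is assumed about the holonomy or the developing map.

We also prove the same two statements, in every dimension, for closed affine manifolds with parallel volume and virtually solvable holonomy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An affine structure on a connected $d$-manifold $M$ is described by a local diffeomorphism $\dev:\wM\to\R^d$, the \emph{developing map}, which is equivariant under a \emph{holonomy} representation $\hol:\pi_1(M)\to\Aff(\R^d)$. The structure is \emph{complete} when $\dev$ is a diffeomorphism. Markus conjectured that this is the case whenever $M$ is closed and carries a parallel volume form. Hopf manifolds, whose developing map misses the origin, show that the volume form is needed.

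Completeness amounts to two assertions: $\dev$ is a covering onto its image, and this image is $\R^d$. Both are known when the holonomy is nilpotent \cite{FGH}, and for flat Lorentzian manifolds by a theorem of Carri\`ere \cite{Car}.

Much of the later work concerns \emph{Kleinian} manifolds. These are quotients $\Gamma\backslash\Omega$ of a domain $\Omega\subset\R^d$ by a discrete affine group acting freely, properly and cocompactly. For them the first assertion holds by hypothesis, and the problem is to prove that $\Omega=\R^d$. Tholozan \cite{Tho} solved it for linear holonomy in $\mathrm U(n,1)$ and in $\SO(3,\mathbb C)$. Diaf, Galiay and Hanounah solved it for flat metrics of signature $(2,2)$ \cite{DGH1}. They also solved it for virtually solvable holonomy, and for linear holonomy in a semisimple group of real rank one \cite{DGH2}. These proofs rely on the properness of the action of $\Gamma$ on $\Omega$.

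\subsection{Main result}

We show that, in signature $(2,2)$, surjectivity holds without the Kleinian hypothesis.

\begin{thmx}\label{A}
Let $M$ be a closed connected flat pseudo-Riemannian manifold of signature $(2,2)$. Then its developing map $\dev:\wM\to\R^{2,2}$ is surjective. More precisely, either $M$ is complete, or every point of $\R^{2,2}$ has infinitely many preimages.
\end{thmx}

The developing image of $\Gamma\backslash\Omega$ is $\Omega$, so Theorem \ref{A} contains the main theorem of \cite{DGH1}. It also shows that $M$ is complete whenever $\dev$ is a covering onto its image, that is, whenever $M$ is \emph{quasi-Kleinian} in the terminology of \cite{Tho}. In that situation the holonomy is not assumed to be discrete, nor to act properly anywhere.

The theorem falls short of the Markus conjecture in signature $(2,2)$: we do not exclude a developing map that is infinite-to-one over every point. Our proof is also specific to this signature. It uses the fact that the symmetric space of $\SO(2,2)$ has the same dimension as $M$, which fails for $\SO(n,2)$ when $n\geq3$.

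\subsection{Strategy of the proof}

The arguments of \cite{Tho,DGH1} produce affine subspaces in $\partial\Omega$, and this step requires a proper action. We study instead the closure $G$ of the holonomy group $\Gamma$, and the $G$-invariant closed set $F$ of points missed by $\dev$.

\subsubsection{Reduction result}

The first step shows that $G$ has to be either solvable or rich in translations.

\begin{propx}\label{B}
Let $M$ be as in Theorem \ref{A}. Assume that $M$ is incomplete and that $\Gamma$ is not virtually solvable. Then:
\begin{enumerate}
\item the Lie algebra of the Zariski closure of the linear holonomy contains one of the two simple factors of $\mathfrak{so}(2,2)$;
\item the translations contained in $G$ form a cocompact subgroup of $\R^{2,2}$.
\end{enumerate}
\end{propx}

Most cases are settled by combining Auslander's theorem with a dimension count, in the manner of Fried and Goldman \cite{FG}. One case resists this method. There the linear holonomy preserves an isotropic plane, and $\Gamma$ acts on the quotient by this plane as a closed surface group. We eliminate it by a geometric study of the isotropic foliation.

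\subsubsection{Invariant measures}

A $\Gamma$-invariant Radon measure $\mu$ on $\R^d$ induces a finite measure on $M$, which vanishes if $\mu$ is supported in $F$. We show that its total mass is unchanged when $\mu$ is averaged over suitable tori. If successive averages turn $\mu$ into a multiple of the volume, the mass is positive, and so $\mu$ cannot be supported in $F$.

It then remains to find an invariant measure on $F$ when $F\neq\varnothing$. In the situation of Proposition \ref{B}, it comes from a theorem of Benoist and Quint \cite{BQ}. In the solvable case it comes from amenability, and the argument works in all dimensions.

\begin{thmx}\label{C}
Let $M$ be a closed connected affine $d$-manifold with parallel volume and virtually solvable holonomy. Then $\dev:\wM\to\R^d$ is surjective. More precisely, either $M$ is complete, or every point of $\R^d$ has infinitely many preimages.
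\end{thmx}

The Kleinian case of Theorem \ref{C} is \cite[Theorem A]{DGH2}. Our proofs do not use the results of \cite{DGH1,DGH2}.

\subsection{Organization of the paper}

Section \ref{s2} gathers the background. Proposition \ref{B} is proved in Section \ref{s3}, except for the case of an invariant isotropic plane, which occupies Section \ref{s4}. Section \ref{s5} contains the averaging lemma. Theorem \ref{A} is proved in Section \ref{s6}. Theorem \ref{C} is proved in Section \ref{s7}, which depends only on Sections \ref{s2} and \ref{s5}.

\section{Preliminaries on affine geometry}\label{s2}

\subsection{Affine manifolds}

Throughout, $M$ is a closed connected affine $d$-manifold with parallel volume. We write $V=\R^d$, identify $V$ with its group of translations, and denote its volume form by $\vol$. We set
\[
\Gamma=\hol(\pi_1(M)),\qquad G=\overline\Gamma\leq\Aff(V),\qquad F=V\setminus\dev(\wM).
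\]
The set $F$ is closed and $\Gamma$-invariant, hence $G$-invariant.

Passing to a finite cover of $M$ does not change $\dev$. By Selberg's lemma, we may therefore assume that $\Gamma$ is torsion-free. We may also assume that it lies in the identity component $\cA$ of its Zariski closure. We denote by $U$ the unipotent radical of $\cA$.

\subsection{Algebraic and cohomological constraints}

\begin{theorem}[Goldman--Hirsch \cite{GH86}]\label{GH}
The group $\Gamma$ preserves no nonempty proper algebraic subset of $V$.
\end{theorem}

It follows that \emph{$U$ acts transitively on $V$}. Indeed, a reductive complement of $U$ fixes a point $x$. The orbit $\cA x=Ux$ is then invariant, and it is algebraic because $U$ is unipotent.

The next lemma expresses the non-vanishing of the volume class \cite{GH84}.

\begin{lemma}\label{volume}
Every smooth equivariant map $\Phi:\wM\to V$ satisfies $\int_M\Phi^*\vol=\vol(M)$. Consequently, if $\Gamma$ acts freely and properly on a contractible manifold $Y$, then $H^d(\Gamma\backslash Y;\R)\neq0$.
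\end{lemma}

\begin{proof}
The homotopy $(1-t)\dev+t\Phi$ is equivariant, so the first claim follows from Stokes' formula. For the second, there is an equivariant map $f:\wM\to Y$, since $Y$ is contractible. A partition of unity gives an equivariant map $\sigma:Y\to V$. The closed form $\sigma^*\vol$ descends to $\Gamma\backslash Y$, and its pullback by $f$ has integral $\vol(M)$.
\end{proof}

\subsection{A completeness criterion}

\begin{lemma}\label{finite}
Assume that $\dev$ is surjective and that $\dev^{-1}(z)$ is finite for some $z\in V$. Then, for every compact $K\subset V$, only finitely many $\gamma\in\pi_1(M)$ satisfy $\hol(\gamma)z\in K$. In particular $\Gamma$ is discrete and $\ker(\hol)$ is finite. If moreover $\Gamma$ acts properly on $V$, then $M$ is complete.
\end{lemma}

\begin{proof}
Since $\dev$ is open and surjective, there is a compact $C\subset\wM$ with $K\subset\dev(C)$. If $\hol(\gamma)z\in K$, then $\gamma^{-1}C$ meets the finite set $\dev^{-1}(z)$. This happens for finitely many $\gamma$.

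If $\Gamma$ acts properly on $V$, then so does $\pi_1(M)$. As it acts cocompactly on $\wM$, the map $\dev$ is proper. It is therefore a covering of $V$, hence a diffeomorphism.
\end{proof}

\subsection{Subgroups of Lie groups}

\begin{theorem}[Auslander, see {\cite[Theorem 8.24]{Rag}}]\label{Aus}
Let $R$ be a closed connected solvable normal subgroup of a Lie group $Q$. Let $Q'\leq Q$ be a closed subgroup whose identity component is solvable. Then the closure of the image of $Q'$ in $Q/R$ has solvable identity component.
\end{theorem}

\begin{theorem}[Benoist--Quint \cite{BQ}]\label{BQ}
Let $\Delta$ be a finitely generated group of affine automorphisms of a torus. Assume that the Zariski closure of its linear part is semisimple without compact factors. Then every orbit closure of $\Delta$ supports a $\Delta$-invariant probability measure.
\end{theorem}

This is the main theorem of \cite{BQ} for the Lie group $\Delta_0\ltimes\R^k$ and its lattice $\Delta_0\ltimes\Z^k$, where $\Delta_0$ is the linear part of $\Delta$.

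\begin{lemma}\label{H1}
Let $A,B$ be real vector spaces of dimension two, and let $\Delta$ be a cocompact lattice in $\SL(A)\times\SL(B)$. Then $H^1(\Delta;A\otimes B)=0$.
\end{lemma}

\begin{proof}
We use Matsushima's formula and the K\"unneth rule \cite[Chapters I and VII]{BW}. They express $H^1(\Delta;A\otimes B)$ as a sum of spaces
\[
H^i(\fsl_2,\SO(2);\pi\otimes A)\otimes H^{1-i}(\fsl_2,\SO(2);\pi'\otimes B),\qquad i\in\{0,1\},
\]
where $\pi,\pi'$ are irreducible unitary representations of $\SL_2(\R)$. One of the two factors has degree zero. It vanishes, because a unitary representation contains no copy of the standard one.
\end{proof}

\section{Algebraic reduction: Proof of Proposition \ref{B}}\label{s3}

We write $V=\R^{2,2}=A\otimes B$, where $A$ and $B$ are planes with area forms, and the metric is the tensor product of these forms. Then
\[
\SO_0(2,2)=(\SL(A)\times\SL(B))/\{\pm(1,1)\}.
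\]
After passing to a finite cover, the images of $\Gamma$ in $\PSL(A)$ and $\PSL(B)$ are torsion-free. We set
\[
\Gamma_A=\ker(\Gamma\to\PSL(B)),\qquad\Gamma_B=\ker(\Gamma\to\PSL(A)).
\]
The linear parts of these two groups lie in $\SL(A)$ and $\SL(B)$ respectively. Let $\fh\subset\fsl(A)\oplus\fsl(B)$ be the Lie algebra of the linear part of $\cA$. In this section $M$ is incomplete and $\fh$ is not solvable.

\begin{lemma}\label{hull}
Up to exchanging $A$ and $B$, we have $\fh=\fh_A\oplus\fsl(B)$ for a subalgebra $\fh_A\subset\fsl(A)$. Moreover, $\cA$ contains all translations.
\end{lemma}

\begin{proof}
Suppose that $\fh$ contains neither simple factor. Its Levi subalgebra is then the graph of an isomorphism $\fsl(A)\to\fsl(B)$. Such a graph is a maximal subalgebra, so it equals $\fh$. It annihilates a non-isotropic line of $V$. Reversing the sign of the metric on this line gives a parallel Lorentzian metric on $M$. Closed flat Lorentzian manifolds are complete \cite{Car}, a contradiction. This proves the first claim.

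The linear part of $U$ is a normal unipotent subgroup of the linear part of $\cA$, so it has dimension at most one. Since $U$ is transitive, $\dim(U\cap V)\geq3$. But $U\cap V$ is an $\SL(B)$-submodule of $V$, so its dimension is even.
\end{proof}

Let $T=G\cap V$, and let $E$ be the linear span of $T$. The subspace $E$ is $\fh$-invariant. Hence it is $0$, or $V$, or an isotropic plane $P=a_0\otimes B$. In the last case $\fh_A$ preserves the line $\R a_0$ and is solvable. We have to prove that $E=V$.

\begin{lemma}\label{discrete}
Assume that $E\neq V$.
\begin{enumerate}
\item If $\fh_A=\fsl(A)$, the image of $\Gamma$ in $\PSL(A)\times\PSL(B)$ is discrete.
\item If $\fh_A$ is solvable, the image of $\Gamma$ in $\PSL(B)$ is discrete, and $\Gamma_A$ acts trivially on $V/E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak g$ of $G$ is normalized by $\Gamma$, so it is an ideal in the Lie algebra of $\cA$. Thus $[\mathfrak g,V]\subset\mathfrak g\cap V\subset E$. If $\mathfrak g$ were not solvable, its linear part would contain $\fsl(A)$ or $\fsl(B)$, and we would get $[\mathfrak g,V]=V$. So $\mathfrak g$ is solvable.

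We apply Theorem \ref{Aus} to $G\leq\cA$ and to the radical of $\cA$. The closure of the image of $\Gamma$ in the semisimple quotient has solvable identity component. This component is normal by Zariski density, hence trivial. This proves both discreteness statements.

Now let $\fh_A$ be solvable. Then $\Gamma/\Gamma_B$ is solvable, so the Zariski closure of $\Gamma_B$ contains the perfect group $\SL(B)\ltimes V$. The linear parts of $\Gamma_A$ and $\Gamma_B$ commute, so $[\Gamma_A,\Gamma_B]\subset T\subset E$. The action of any $\gamma\in\Gamma_A$ on $V/E$ therefore commutes with that of $\SL(B)\ltimes V$. It is a translation by an $\SL(B)$-invariant vector, and this vector is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{B}]
The first assertion is contained in Lemma \ref{hull}. For the second, we exclude the cases $E=0$ and $E=P$.

Suppose that $E=0$ and $\fh_A$ is solvable. By Lemma \ref{discrete}, $\Gamma$ embeds discretely in $\PSL(B)$. It acts freely and properly on $\HH$, which contradicts Lemma \ref{volume}.

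Suppose that $E=0$ and $\fh_A=\fsl(A)$. An element of $\Gamma$ with linear part $\pm1$ has its square in $T=0$, so it is trivial. Thus $\Gamma$ acts freely and properly on $\HH\times\HH$. By Lemma \ref{volume} the quotient is compact. Lemma \ref{H1}, applied to the preimage of the linear holonomy in $\SL(A)\times\SL(B)$, gives $H^1(\Gamma;V)=0$. So $\Gamma$ fixes a point of $V$, which contradicts Theorem \ref{GH}.

The case $E=P$ is excluded by Lemma \ref{discrete} and Proposition \ref{plane} below. Hence $T$ spans $V$, and is therefore cocompact.
\end{proof}

\section{Holonomy preserving an isotropic plane}\label{s4}

We keep the notation of Section \ref{s3}.

\begin{prop}\label{plane}
The following three conditions cannot hold simultaneously:
\begin{enumerate}
\item $\fh$ contains $\fsl(B)$ and preserves the plane $P=a_0\otimes B$;
\item the image $\Lambda=\Gamma/\Gamma_A$ of $\Gamma$ in $\PSL(B)$ is discrete and torsion-free;
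\item $\Gamma_A$ acts trivially on $V/P$.
\end{enumerate}
\end{prop}

For the rest of the section we assume that they hold.

\subsection{The quotient geometry}

As in \cite{DGH1}, we consider the action of $\Gamma$ on $V/P$. Complete $a_0$ to a basis $(a_0,a_1)$ of $A$, and write the points of $V$ as $a_1\otimes s+a_0\otimes p$ with $s,p\in B$. The elements of $\Gamma$ have the form
\begin{equation}\label{form}
(s,p)\longmapsto(\lambda hs+c,\ \lambda^{-1}hp+\kappa hs+c'),
\end{equation}
where $\lambda>0$, $h\in\SL(B)$, $\kappa\in\R$ and $c,c'\in B$. The action on $V/P=B$ factors through $\Lambda$, and so do $\lambda$ and $h$. By Theorem \ref{GH}, $\Lambda$ has no fixed point in $B$.

Let $\Sigma=\Lambda\backslash\HH$. We fix smooth equivariant maps
\[
f:\wM\to\HH,\qquad\sigma:\HH\to B.
\]

\begin{lemma}\label{closed}
The surface $\Sigma$ is closed, and $\lambda\equiv1$.
\end{lemma}

\begin{proof}
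By a partition of unity, there is an equivariant map $\Phi=(s,p):\wM\to V$ with $s=\sigma\circ f$. The group $\Gamma$ acts affinely on the set of complements $\{(v,\beta v):v\in B\}$ of $P$, indexed by $\beta\in\R$. So there is also an equivariant function $\beta:\wM\to\R$. Put $\theta=dp-\beta\,ds$. The forms $ds$, $\theta$ and $d\beta$ transform by $\lambda h$, $\lambda^{-1}h$ and $\lambda^{-2}$ respectively, and
\[
d\theta=-d\beta\wedge ds.
\]
Let $\omega$ be the area form of $B$. By Lemma \ref{volume},
\[
I:=\int_M\omega(ds,ds)\wedge\omega(\theta,\theta)\neq0.
\]

Suppose that $\Sigma$ is not closed, or that $\lambda\not\equiv1$. Then $H^2(\Sigma;\R_{\lambda^2})=0$. Hence $\omega(ds,ds)=d\eta$, where $\eta$ is pulled back from $\Sigma$ and transforms by $\lambda^2$.

The form $\eta\wedge ds$ is also pulled back from $\Sigma$, and it transforms by $\lambda^3h$. This representation is irreducible, so it has no coinvariants, and the second cohomology of $\Sigma$ with these coefficients vanishes. Thus $\eta\wedge ds=d\zeta$ for a form $\zeta$ transforming by $\lambda^3h$. Integrating by parts twice gives
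\[
I=\pm2\int_Md\beta\wedge\omega(\eta\wedge ds,\theta)=\pm2\int_Md\beta\wedge\omega(\zeta,d\theta).
\]
The last integrand contains $d\beta$ twice, so $I=0$. This is a contradiction.
\end{proof}

Let $\hM=\wM/\hol^{-1}(\Gamma_A)$. The group $\Lambda$ acts freely, properly and cocompactly on $\hM$. The map $f$ descends to a \emph{proper} map $f:\hM\to\HH$. The first component of $\dev$ descends to a submersion $\delta:\hM\to B$.

We call \emph{leaves} the connected components of the fibers of $\delta$. They are closed subsets of $\hM$. By \eqref{form}, they are affine surfaces modeled on $B$ whose holonomy consists of translations.

We regard a point $b\in\HH$ as a Euclidean norm $|\cdot|_b$ on $B$ with area form $\omega$. With curvature $-1$, we have $|v|_b\leq e^{d(b,b')/2}|v|_{b'}$. We give the leaves the Riemannian metric equal to $|\cdot|_{f(x)}$ at the point $x$. This metric is $\Lambda$-invariant and complete, and its area form is the parallel form $\omega$. By cocompactness, there are constants $\varepsilon,a,C_1>0$ with the following properties.
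\begin{enumerate}
\item[(P1)] At each point, the affine exponential map of the leaf is defined and injective on the ball of radius $\varepsilon$. It sends each radius of this ball to a path of length at most $1$.
\item[(P2)] Riemannian unit balls in leaves have area at least $a$.
\item[(P3)] The map $f$ is $C_1$-Lipschitz on each leaf.
\item[(P4)] For each $\rho>0$, the area of $\delta^{-1}(z)\cap f^{-1}(B(m,\rho))$ is bounded independently of $z\in B$ and $m\in\HH$.
\end{enumerate}
For (P4), move $m$ into a fixed compact set by an element of $\Lambda$. Then $f^{-1}(B(m,\rho))$ lies in a fixed compact subset of $\hM$. This subset is covered by finitely many charts in which $\delta$ is a projection.

\subsection{Convexity of the leaves}

The following lemma is a version, for leaves, of the convexity argument of Carri\`ere \cite{Car}.

\begin{lemma}\label{convex}
The universal cover $\widetilde\cL$ of a leaf $\cL$ develops diffeomorphically onto a convex domain of $B$.
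\end{lemma}

\begin{proof}
Fix $x\in\widetilde\cL$, and let $\mathcal U\subset B$ be the domain of the affine exponential map $\exp_x$. It is open and star-shaped. We first show that it is convex.

Take two linearly independent vectors of $\mathcal U$, and choose coordinates $(u,v)$ in which they are $(1,0)$ and $(0,1)$. For $0<\alpha<1$, let
\[
R_\alpha=\{u,v\geq0,\ u^\alpha+v^\alpha\leq1\}.
\]
These compact sets increase continuously with $\alpha$, and $R_\alpha\subset\mathcal U$ for small $\alpha$.

Suppose that there is a first $\alpha<1$ with $R_\alpha\not\subset\mathcal U$. Put $\psi=1-u^\alpha-v^\alpha$. Then $\mathcal U$ contains $\{u,v>0,\ \psi>0\}$ and misses a point $y$ of the open quadrant with $\psi(y)=0$. The points $x_t=\exp_x(ty)$ leave every compact set as $t\to1$, since otherwise the geodesic would extend.

The $\varepsilon$-ball of $|\cdot|_{f(x_t)}$ is an ellipse whose area does not depend on $t$. Centered at $ty$, it therefore contains a segment of Euclidean half-length $\rho$, where $\rho>0$ is independent of $t$. We take $\rho$ so small that the closed disc $D$ of center $y$ and radius $2\rho$ lies in the open quadrant.

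The Hessian of $\psi$ is positive definite on $D$. So, for $t$ close to $1$, the function $\psi$ increases along one half of the segment. At the endpoint $e_t$ of that half we have $\psi(e_t)\geq c$, for a constant $c>0$. This half-segment lies in $\mathcal U$, and its image under $\exp_x$ is a geodesic issued from $x_t$. By (P1), $x_t$ is at distance at most $1$ from $\exp_x(e_t)$. But $e_t$ stays in the compact subset $D\cap\{\psi\geq c\}$ of $\mathcal U$. So $x_t$ stays in a compact set, a contradiction.

Hence $\mathcal U$ contains every $R_\alpha$, and so the interior of the triangle spanned by the two vectors. As $\mathcal U$ is open, we may apply this to slightly longer vectors. This shows that $\mathcal U$ is convex.

It remains to see that the open set $\exp_x(\mathcal U)$ is closed. Let $x'$ be a point of its closure, and let $O$ be a convex chart around $x'$. We normalize the developing map so that it is inverse to $\exp_x$. The developed image of $O$ meets $\mathcal U$ in a convex set, over which $\exp_x$ takes values in $O$. If $y'$ is the developed image of $x'$, then $ty'\in\mathcal U$ for $t<1$, and $\exp_x(ty')\to x'$ as $t\to1$. Thus $x'\in\exp_x(\mathcal U)$.
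\end{proof}

Consequently, $\pi_1(\cL)$ is a discrete group of translations preserving a convex domain. A noncompact leaf is therefore a plane or a cylinder.

\subsection{Cutting the hyperbolic plane}

For $z\in B$ and $b\in\HH$, we set
\[
\varphi_z(b)=|z-\sigma(b)|_b.
\]
By cocompactness, there is $C_0$ such that $|d\sigma(\xi)|_b\leq C_0$ for every unit tangent vector $\xi$ at any point $b$. For the same reason, there is $R\geq2C_0$ such that
\begin{equation}\label{R}
\varphi_{\delta(x)}(f(x))\leq R\qquad\text{for all }x\in\hM.
\end{equation}
A leaf above $z$ is thus mapped by $f$ into $\{\varphi_z\leq R\}$. We now show that this set can be disconnected by pieces of bounded size.

\begin{lemma}\label{cut}
There is $t_0>0$ with the following property. Let $z\in B$, let $b_0,b_1\in\{\varphi_z\leq R\}$, and let $m$ be an interior point of the segment $[b_0,b_1]$. Then there are two geodesic rays from $m$ whose union separates $b_0$ from $b_1$, and meets $\{\varphi_z\leq R\}$ only at distance at most $t_0$ from $m$.
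\end{lemma}

\begin{proof}
Along a unit speed geodesic $b(t)$, there are linear coordinates $v_\pm$ on $B$ such that
\begin{equation}\label{norm}
|v|_{b(t)}^2=e^tv_+^2+e^{-t}v_-^2.
\end{equation}
Put $w_\pm(t)=e^{\pm t/2}(z-\sigma(b(t)))_\pm$. Then
\[
\varphi_z(b(t))^2=w_+^2+w_-^2,\qquad|w_\pm'\mp\tfrac12w_\pm|\leq C_0.
\]
Hence, for any $\rho\geq R$, each of the conditions $|w_+|>\rho$ and $|w_-|\leq\rho$ persists as $t$ increases. In particular $|w_\pm|\leq R$ along $[b_0,b_1]$, so that $\varphi_z(m)\leq2R$.

We claim that there is $t_0$ with the following property. Whenever $\varphi_z(m)\leq2R$, every closed arc of directions at $m$ of length $\pi/2$ contains a ray with $|w_+(t_0)|>R$.

Suppose not, and take counterexamples with $t_0\to\infty$. Using $\Lambda$, we may assume that their base points stay in a compact set. The corresponding points $z$ are then bounded. In the limit, we find a point $z$ and an arc of rays along which $|w_+|\leq R$ and $|w_-|\leq2R$ for all $t\geq0$. So $\varphi_z\leq3R$ on an angular sector.

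A sector contains arbitrarily large balls. Recentering these balls with $\Lambda$ and taking another limit, we obtain $z'\in B$ such that $\varphi_{z'}$ is bounded on $\HH$. Such a point is unique, because $b\mapsto|v|_b$ is unbounded for $v\neq0$. It is therefore fixed by $\Lambda$, a contradiction.

We apply the claim to the two arcs centered at the directions normal to $[b_0,b_1]$ at $m$. The two resulting rays satisfy $\varphi_z>R$ after time $t_0$, and their union separates $b_0$ from $b_1$.
\end{proof}

\subsection{Compactness of the leaves}

\begin{lemma}\label{compact}
Every leaf is compact.
\end{lemma}

\begin{proof}
Let $\cL\subset\delta^{-1}(z)$ be a noncompact leaf. Since $f$ is proper, we can choose $x_0,x_1\in\cL$ with $f(x_0)$ and $f(x_1)$ arbitrarily far apart. Let $m$ be a point of $[f(x_0),f(x_1)]$ at distance at least $\ell$ from both ends, where $\ell>t_0+1$ will be fixed below. No constant in this proof depends on $x_0$, $x_1$ or $m$.

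\smallskip
\emph{Step 1: a small separating curve.}
Consider the preimage in $\cL$ of the two rays given by Lemma \ref{cut}. It separates $x_0$ from $x_1$. By \eqref{R}, it is compact and lies above the closed ball of center $m$ and radius $t_0$.

Take a compact subsurface of $\cL\cap f^{-1}(B(m,t_0+1))$ containing this preimage in its interior. Its boundary separates $x_0$ from $x_1$. Since $\cL$ is a plane or a cylinder, every simple closed curve disconnects it. Hence a single boundary circle $c$ separates $x_0$ from $x_1$.

By (P3) and (P4), the $1$-neighborhood of $c$ in $\cL$ has bounded area. As $c$ is connected, (P2) bounds its diameter in $\cL$ by a constant $r$. Fix a point $y\in c$.

\smallskip
\emph{Step 2: if $\ell$ is large enough, there is a noncontractible loop at $y$ of length at most $2r+2$.}
Otherwise, the ball of center $y$ and radius $r+1$ lifts to $\widetilde\cL$, and $c$ bounds a disc $\Delta\subset\cL$. By (P3), the lift of $c$ develops inside a $|\cdot|_{f(y)}$-disc of radius $r'=(r+1)e^{C_1(r+1)/2}$. By Lemma \ref{convex}, the area of $\Delta$ is then at most $\pi r'^2$.

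One of $x_0,x_1$ lies in $\Delta$. By (P3), its distance to $c$ is at least $(\ell-t_0-1)/C_1$. Placing disjoint unit balls along a shortest path to $c$ and using (P2), we see that the area of $\Delta$ exceeds $\pi r'^2$ once $\ell$ is large. We fix such an $\ell$.

\smallskip
\emph{Step 3: conclusion.}
By Step 2, $\cL$ is a cylinder. Let $\tau\in B$ be a translation generating $\pi_1(\cL)$. The holonomy of the loop of Step 2 is a nonzero multiple of $\tau$, so $|\tau|_{f(y)}$ is bounded above. On the other hand $|\tau|_{f(y)}\geq\varepsilon$ by (P1), since the geodesic from $y$ with initial vector $\tau$ returns to $y$ at time $1$. As $d(f(y),m)\leq t_0+1$, there is a constant $C$ such that
\[
C^{-1}\leq|\tau|_m\leq C.
\]
This holds for all $m$ in a geodesic segment that can be taken arbitrarily long. But \eqref{norm} gives
\[
|\tau|^2_{b(t)}+|\tau|^2_{b(-t)}=2\cosh(t)\,|\tau|^2_{b(0)},
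\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
The leaves are compact components of the fibers of a submersion, so each of them has a saturated product neighborhood. The space of leaves is therefore a connected Hausdorff surface $S$, and $\hM\to S$ is a fibration with compact fibers.

The torsion-free group $\Lambda$ acts properly and cocompactly on $S$, hence freely. The map $\delta$ induces an equivariant local diffeomorphism $S\to B$. Thus $\Lambda\backslash S$ is a closed affine surface whose fundamental group surjects onto $\Lambda$. By Benz\'ecri's theorem \cite{Ben}, a closed affine surface has zero Euler characteristic. So $\Lambda$ is virtually abelian, which contradicts $\fsl(B)\subset\fh$.
\end{proof}

\section{Averaging invariant measures}\label{s5}

We return to an arbitrary closed affine $d$-manifold $M$ with parallel volume. Let $\mu$ be a $\Gamma$-invariant Radon measure on $V$. Its pullback by the local diffeomorphism $\dev$ descends to a measure on $M$, whose total mass we denote by $\mathbf m(\mu)$. Then
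\begin{equation}\label{mass}
\mathbf m(\vol)>0,\qquad\text{and}\qquad\mathbf m(\mu)=0\ \text{ if $\mu$ is supported in }F.
\end{equation}

The lemma below is modeled on Nomizu's computation of the cohomology of nilmanifolds \cite{Nom}. Note that it involves no properness assumption.

\begin{lemma}\label{average}
Let $Z\leq\Aff(V)$ be a connected unipotent group and let $Z'\leq Z$ be a closed subgroup, both normalized by $\Gamma$. Assume that $Z'$ contains $[Z,Z]$ and that $Z/Z'$ is compact. Let $\mu$ be a Radon measure on $V$ invariant under $\Gamma$ and $Z'$, and let $\bar\mu$ be its average over the torus $Z/Z'$. Then $\bar\mu$ is invariant under $\Gamma$ and $Z$, and
\[
\mathbf m(\bar\mu)=\mathbf m(\mu).
\]
\end{lemma}

\begin{proof}
Conjugation by $\Gamma$ preserves the Haar probability measure of $Z/Z'$, so $\bar\mu$ is $\Gamma$-invariant. It is clearly $Z$-invariant.

Let $\mathcal D$ be the space of $Z'$-invariant generalized functions on $V$ whose average over $Z/Z'$ is zero. It is stable under $\Gamma$ and $Z$. We have $\mu-\bar\mu=\phi\vol$ for a $\Gamma$-invariant element $\phi\in\mathcal D$.

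We view the Lie algebra $\fz$ of $Z$ as an algebra of divergence-free vector fields on $V$. Let $C_k=\Lambda^k\fz\otimes\mathcal D$ be the Chevalley--Eilenberg complex, with differential $\partial:C_k\to C_{k-1}$. By Cartan's formula, and with the appropriate sign convention for $\partial$, the map
\[
\Psi(X_1\wedge\dots\wedge X_k\otimes\psi)=\iota_{X_1}\cdots\iota_{X_k}(\psi\vol)
\]
is a $\Gamma$-equivariant chain map to the de Rham complex of currents on $V$. Here $C_k$ is placed in degree $d-k$.

We claim that $C_*$ is exact. For $X\in\fz$, the operator $\ad_X\otimes1+1\otimes X$ is homotopic to zero, the homotopy being exterior multiplication by $X$. Since $\fz$ acts on $\mathcal D$ by commuting operators, $1\otimes X$ is itself a chain map. On homology it agrees with $-\ad_X\otimes1$, so it is nilpotent there.

Now choose $X_1,\dots,X_r\in\fz$ projecting to a basis of the Lie algebra of $Z/Z'$. The chain map $1\otimes\sum X_i^2$ is nilpotent on homology. It is also invertible: on $\mathcal D$, the operator $\sum X_i^2$ is inverted by convolution with the Green function of the torus. This proves the claim.

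Each $C_k$ is a $\pi_1(M)$-module, and so defines a locally constant sheaf on $M$. These sheaves form a bounded exact complex, whose hypercohomology vanishes. The map $\dev^*\circ\Psi$ sends this complex to the complex of sheaves of currents on $M$. The element $\phi\in C_0$ is a global cocycle of degree $d$, so its image has zero class in $H^d(M;\R)$. The integral of this image is $\mathbf m(\mu)-\mathbf m(\bar\mu)$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s6}

Assume that $M$ is incomplete. We have to show that every fiber of $\dev$ is infinite. If $\Gamma$ is virtually solvable, this is Theorem \ref{C}. Otherwise, we use the notation and the results of Section \ref{s3}. We have $\fh=\fh_A\oplus\fsl(B)$, and $T=G\cap V$ is cocompact in $V$. The group $\Gamma$ acts by affine automorphisms on the torus $V/T$, which may be reduced to a point.

\smallskip
\emph{Step 1: the developing map is surjective.}
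Suppose that $F\neq\varnothing$. We first show that the compact invariant set $F/T$ supports a $\Gamma$-invariant probability measure. The Lie algebra of $V/T$ is a quotient module of $V$. So, if $\fh_A=\fsl(A)$, Theorem \ref{BQ} applies directly to $\Gamma$.

If $\fh_A$ is solvable, then $\Gamma/\Gamma_B$ is solvable, and the linear part of $\Gamma_B$ is Zariski dense in $\SL(B)$. By the Tits alternative, $\Gamma_B$ is an increasing union of finitely generated subgroups whose linear parts are also Zariski dense in $\SL(B)$. By Theorem \ref{BQ}, each of them preserves a probability measure on $F/T$. A weak limit of these measures is $\Gamma_B$-invariant. The $\Gamma_B$-invariant probability measures on $F/T$ thus form a nonempty compact convex set. The amenable group $\Gamma/\Gamma_B$ has a fixed point in it.

Write the resulting measure as a generalized function times the Haar measure of $V/T$. Pull this function back to $V$ and multiply it by $\vol$. We obtain a nonzero Radon measure $\mu$, supported in $F$ and invariant under $\Gamma$ and $T$.

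We apply Lemma \ref{average} with $Z=V$ and $Z'=T$. The average $\bar\mu$ is a positive multiple of $\vol$, so $\mathbf m(\mu)>0$. This contradicts \eqref{mass}.

\smallskip
\emph{Step 2: no fiber is finite.}
Suppose that $\dev^{-1}(z)$ is finite. By Step 1 and Lemma \ref{finite}, $\Gamma$ is discrete, so $T\leq\Gamma$. Choose a compact set $K\subset V$ with $K+T=V$. Every coset of $T$ in $\Gamma$ contains an element sending $z$ into $K$. By Lemma \ref{finite}, $\Gamma/T$ is finite. Then $\Gamma$ is virtually abelian, a contradiction. \qed

\section{Proof of Theorem \ref{C}}\label{s7}

After passing to a finite cover, $\cA$ is solvable. Its commutator subgroup $N=[\cA,\cA]$ is a connected unipotent group contained in $U$. Let
\[
N=N_1\supset N_2\supset\dots\supset N_{k+1}=\{1\}
\]
be its lower central series. The $j$-th term of the lower central series of $[\Gamma,\Gamma]$ is Zariski dense in $N_j$. A closed Zariski dense subgroup of a connected unipotent group is cocompact \cite[Theorem 2.1]{Rag}. Hence $G\cap N_j$ is cocompact in $N_j$ for every $j$.

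Fix $x\in V$. Since $U$ is transitive, the space of $N$-orbits in $V$ is the vector group $W=U/NU_x$. As $\cA/N$ is abelian, the action of $\cA$ on $W$ commutes with that of $U$. It is therefore an action by translations, given by a homomorphism $\tau:\cA\to W$.

The subgroup $\tau(\Gamma)$ spans $W$. Otherwise, the preimage in $V$ of its span would be a proper invariant subset. This subset is an orbit of a connected unipotent group, hence algebraic, and this contradicts Theorem \ref{GH}.

We first construct a connected hull of $G$, as is done for discrete groups in \cite{FG}.

\begin{lemma}\label{S}
There is a closed connected solvable subgroup $S\leq\cA$ that contains $G$ as a cocompact subgroup and acts transitively on $V$.
\end{lemma}

\begin{proof}
Since $G\cap N$ is cocompact in $N$, the group $GN$ is closed and contains $G$ cocompactly. The connected abelian Lie group $\cA/N$ is the product of a torus and a vector space. Let $S/N$ be the product of this torus with the linear span of the projection of $GN/N$. Then $GN$ is cocompact in $S$. The connected group $\tau(S)$ contains a spanning subset of $W$, so $\tau(S)=W$. As $S$ contains $N$, it is transitive on $V$.
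\end{proof}

\begin{lemma}\label{exist}
Every nonempty closed $G$-invariant set $F'\subset V$ supports a nonzero $G$-invariant Radon measure.
\end{lemma}

\begin{proof}
Write $V=S/S_x$. The groups $S$ and $S_x$ are amenable, and they act on the right on the compact space $G\backslash S$. So $G\backslash S$ carries an $S$-invariant volume. Moreover, the nonempty closed $S_x$-invariant set $\{Gs:sx\in F'\}$ supports an $S_x$-invariant probability measure.

Write this measure as a generalized function times the invariant volume, and pull the function back to $S$. We get a nonzero nonnegative generalized function on $S$, invariant under $G$ on the left and under $S_x$ on the right. It descends to a $G$-invariant generalized function on $S/S_x=V$, supported in $F'$. Its product with $\vol$ is the required measure.
\end{proof}

\begin{lemma}\label{positive}
Every nonzero $G$-invariant Radon measure $\mu$ on $V$ satisfies $\mathbf m(\mu)>0$.
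\end{lemma}

\begin{proof}
We apply Lemma \ref{average} successively for $j=k,k-1,\dots,1$, with
\[
Z=N_j,\qquad Z'=(G\cap N_j)N_{j+1}.
\]
The group $Z'$ is closed because $G\cap N_{j+1}$ is cocompact in $N_{j+1}$. At each step we obtain a nonzero positive measure with the same value of $\mathbf m$. It is invariant under $N_j$ and under $\Gamma$, hence under $G$.

After the last step, the measure is $\vol$ times a generalized function pulled back from $W$. This function is invariant under the cocompact subgroup $\overline{\tau(\Gamma)}$ of $W$. We apply Lemma \ref{average} once more, with
\[
Z=U,\qquad Z'=U\cap\tau^{-1}\bigl(\overline{\tau(\Gamma)}\bigr).
\]
The resulting measure is nonzero and $U$-invariant, so it equals $c\vol$ with $c>0$. Thus $\mathbf m(\mu)=c\,\mathbf m(\vol)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Lemmas \ref{exist} and \ref{positive}, together with \eqref{mass}, show that $F$ is empty. So $\dev$ is surjective.

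Suppose that $\dev^{-1}(z)$ is finite for some $z$. By Lemma \ref{finite}, $G=\Gamma$ and the orbit map $\gamma\mapsto\gamma z$ is proper. We have $S=C\Gamma$ for some compact set $C$, so the orbit map $s\mapsto sz$ of $S$ is proper as well. Hence $S_z$ is compact, and $S$ acts properly on $V=S/S_z$. So does its discrete subgroup $\Gamma$. By Lemma \ref{finite}, $M$ is complete.
\end{proof}

\begin{thebibliography}{DGH2}

\bibitem[Ben]{Ben} J.-P. Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960), 229--332.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (III)}, Ann. of Math. 178 (2013), 1017--1059.

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

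\bibitem[Car]{Car} Y. Carri\`ere, \emph{Autour de la conjecture de L. Markus sur les vari\'et\'es affines}, Invent. Math. 95 (1989), 615--628.

\bibitem[DGH1]{DGH1} F. Diaf, B. Galiay and M. Hanounah, \emph{Completeness of closed Kleinian flat pseudo-Riemannian manifolds of signature $(2,2)$}, arXiv:2601.01276.

\bibitem[DGH2]{DGH2} F. Diaf, B. Galiay and M. Hanounah, \emph{On divisible domains of the flat affine space with parallel volume}, arXiv:2611.19331.

\bibitem[FG]{FG} D. Fried and W. M. Goldman, \emph{Three-dimensional affine crystallographic groups}, Adv. Math. 47 (1983), 1--49.

\bibitem[FGH]{FGH} D. Fried, W. M. Goldman and M. W. Hirsch, \emph{Affine manifolds with nilpotent holonomy}, Comment. Math. Helv. 56 (1981), 487--523.

\bibitem[GH84]{GH84} W. M. Goldman and M. W. Hirsch, \emph{The radiance obstruction and parallel forms on affine manifolds}, Trans. Amer. Math. Soc. 286 (1984), 629--649.

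\bibitem[GH86]{GH86} W. M. Goldman and M. W. Hirsch, \emph{Affine manifolds and orbits of algebraic groups}, Trans. Amer. Math. Soc. 295 (1986), 175--198.

\bibitem[Nom]{Nom} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. 59 (1954), 531--538.

\bibitem[Rag]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Tho]{Tho} N. Tholozan, \emph{Sur la compl\'etude de certaines vari\'et\'es pseudo-riemanniennes localement sym\'etriques}, Ann. Inst. Fourier 65 (2015), 1921--1952.

\end{thebibliography}

\end{document}
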